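\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\on}{\operatorname}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\ld}{\check}
\renewcommand{\mod}{\text{--}\mathsf{mod}}
\newcommand{\Vect}{\mathsf{Vect}}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\QCoh}{\mathsf{QCoh}}
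\newcommand{\IndCoh}{\mathsf{IndCoh}}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\TwoHom}{\mathsf{Hom}}
\newcommand{\TwoEnd}{\mathsf{End}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\Fun}{\on{Fun}}
\newcommand{\Op}{\on{Op}}
\newcommand{\Isom}{\on{Isom}}
\newcommand{\Gr}{\on{Gr}}
\newcommand{\Av}{\on{Av}}
\newcommand{\Oblv}{\on{Oblv}}
\newcommand{\Res}{\on{Res}}
\newcommand{\id}{\on{id}}
\newcommand{\ins}{\on{ins}}
\newcommand{\spe}{\on{sp}}
\newcommand{\colim}{\on{colim}}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}}

\begin{document}

\title{A linkage principle for affine Harish-Chandra bimodules at the critical level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Raskin showed that sheaves on opers on the punctured disc act on the DG category of critical level Kac-Moody modules, commuting with the loop group. An equivariant endofunctor of this category therefore carries a left oper and a right oper. We prove that for a compact functor these two opers are related by a canonical gauge transformation. In other words, the two actions of the Feigin-Frenkel center extend to an action of functions on the isomonodromy groupoid. No bound on ramification is imposed.

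As an application, there are no nonzero equivariant functors between the fibers at two opers with non-isomorphic local systems. In particular, each fiber determines its local system. For simply connected groups, we also identify the self-extensions of the identity functor with differential forms on opers.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}

Fix an algebraically closed field $k$ of characteristic zero and a connected reductive group $G$ over $k$, with Langlands dual group $\ld G$. Put $K=k((t))$ and $O=k[[t]]$. Let $\sC=\widehat{\fg}_{crit}\mod$ be the renormalized DG category of Kac-Moody modules at the critical level, with its strong action of $G(K)$.

Feigin and Frenkel \cite{FF} identified the center $\fZ$ of the completed enveloping algebra with functions on $\Op$, the indscheme of $\ld G$-opers on the punctured disc. The main application in \cite{Ra}, Theorem 11.18.1, lifts the action of $\fZ$ to an action of $\IndCoh^!(\Op)$ on $\sC$ commuting with $G(K)$. (It is stated there dually, as a coaction.) Equivalently, it gives a monoidal functor
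\[
\iota:\IndCoh^!(\Op)\to \sH\coloneqq \TwoEnd_{G(K)}(\sC)
\]
to the category of \emph{affine Harish-Chandra bimodules}. In particular, each $\chi\in\Op(k)$ defines a $G(K)$-category
\[
\sC_\chi\coloneqq \sC\otimes_{\IndCoh^!(\Op)}\Vect .
\]

\subsection{}

According to \cite{FG1}, the Langlands parameter of $\sC_\chi$ should be the local system underlying $\chi$. So an equivariant functor may change the oper, but it should never change the local system. The existence of $\iota$ says nothing about this. Our purpose is to strengthen Raskin's theorem so that it does.

Fix a principal $\mathfrak{sl}_2$-triple in $\ld\fg$ with nilpotent elements $p_{\pm1}$. We write opers in their canonical form $\partial_t+A$, where $A\in p_{-1}+\ld\fg^{p_1}((t))$. The \emph{isomonodromy groupoid} is the ind-affine indscheme $\Isom$ with
\begin{equation}\label{eq:isom}
\Isom(R)=\{(A_1,A_2,g)\in \Op(R)^2\times \ld G(R((t)))\ :\ \partial_t g=gA_1-A_2g\}.
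\end{equation}
The equation is read in each representation of $\ld G$. Thus $\Isom$ is the fiber product of $\Op$ with itself over local systems on the punctured disc.

\subsection{}

For $F\in\sH$ and $b\in\fZ$, the functor $\iota$ provides two endomorphisms $b^\ell$ and $b^r$ of $F$. On $F(M)$, they are $b_{F(M)}$ and $F(b_M)$ respectively.

\begin{thm}\label{t:main}
The category $\sH$ is compactly generated. For every compact $F\in\sH$ there is a canonical continuous homomorphism to a discrete ring
\[
\zeta_F:\Fun(\Isom)\to H^0\End_{\sH}(F)
\]
with the following properties.
\begin{enumerate}
\item Every morphism $F\to F'[i]$ between compact objects intertwines $\zeta_F$ and $\zeta_{F'}$.
\item The restrictions of $\zeta_F$ along the two projections $\Isom\to\Op$ are $b\mapsto b^\ell$ and $b\mapsto b^r$.
\end{enumerate}
\end{thm}

Concretely, let $Z_F$ be the center of the ring $H^0\End(F)$. The two actions of $\fZ$ define opers $A_F^\ell,A_F^r\in\Op(Z_F)$. The theorem produces a gauge transformation $g_F\in\ld G(Z_F((t)))$ between them.

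\subsection{}

From this we deduce the following linkage principle.

\begin{thm}\label{t:linkage}
Let $\chi,\chi'\in\Op(k)$ be opers whose underlying $\ld G$-local systems are not isomorphic.
\begin{enumerate}
\item Every $G(K)$-equivariant functor $\sC_\chi\to\sC_{\chi'}$ is zero.
\item Let $M\in\sC^\heartsuit$ have central character $\chi$, and let $F\in\sH$. Then no cohomology module of $F(M)$ has a nonzero submodule or quotient with central character $\chi'$.
\end{enumerate}
Moreover, each $\sC_\chi$ is nonzero. Hence the $G(K)$-category $\sC_\chi$ determines the local system underlying $\chi$ up to isomorphism.
\end{thm}

We emphasize that the opers may have arbitrary irregular singularities, and that the local system is recovered exactly, not just up to semisimplification.

\begin{rem}
In finite dimensions, the left and right infinitesimal characters of a Harish-Chandra bimodule have representatives $\lambda,\mu$ differing by a weight of $G$. That says that $\partial_t+\lambda/t$ and $\partial_t+\mu/t$ are gauge equivalent. Theorem \ref{t:linkage} is the affine counterpart of this fact.
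\end{rem}

\subsection{The unit bimodule}

We also find all derived central symmetries of $\sC$ that commute with the loop group. Write $\Op=\colim_n\Op_n$, where $\Op_n$ is the spectrum of the image of $\fZ$ in the endomorphisms of $\bV_n\coloneqq\on{ind}_{t^n\fg[[t]]}^{\widehat\fg_{crit}}(k)$. Put $\Omega^p(\Op)=\lim_n\Omega^p(\Op_n)$.

\begin{thm}\label{t:unit}
Suppose $G$ is semisimple and simply connected. For every $p$ there is an isomorphism of $\fZ$-modules
\[
\Ext^p_{\sH}(\id_\sC,\id_\sC)\simeq\Omega^p(\Op).
\]
For $p=0$, it is inverse to the map induced by $\iota$.
\end{thm}

The Lie algebroid of $\Isom$ is $\Omega^1(\Op)$, see \cite{FG1}. So the right hand side is what one expects for the self-extensions of the unit section of $\Isom$.

\subsection{What is not proved}

Local geometric Langlands predicts a monoidal equivalence between $\sH$ and ind-coherent sheaves on $\Isom$. The theorems above are consequences of that prediction, but we do not prove the equivalence itself. In particular, we do not prove the conjecture from \cite{FG1} that gauge equivalent opers have equivalent fibers. Also, Theorem \ref{t:main} concerns the homotopy category of compact objects: we do not construct a homotopy coherent action of $\IndCoh^!(\Isom)$.

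\subsection{Relation to earlier work}

Much more is known for unramified and unipotent local systems: see \cite{FG1}, \cite{FG2}, \cite{RY}, \cite{GLC2} and \cite{Nam}. For general ramification, Moy-Prasad theory relates the depth of a $G(K)$-category to the slope of its parameter \cite{CK}, \cite{Y1}. Further work in that direction is announced in \cite{Y2}. As far as we know, Theorems \ref{t:main} and \ref{t:linkage} have not been proved before.

The idea of deducing results about general modules by fusion from the \emph{birth of opers} of \cite{BD} is due to Frenkel and Gaitsgory \cite{FG2}. They use nearby cycles on the affine flag variety, and their modules are Iwahori-integrable. More broadly, the expectation that Langlands parameters can be read off from factorization module structures is well known; see \cite{CFGY} and \cite{Bog}.

Here we fuse functors instead of modules. We place $F$ at the origin and a \emph{vacuum bimodule} at a nearby point $z$. The birth of opers supplies a gauge transformation for the vacuum bimodule. The pair extends across $z=0$, and ind-properness of the affine Grassmannian shows that the extension is compact relative to the $z$-line. Therefore that gauge transformation has a Laurent expansion in $z$, and this expansion is $g_F$.

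The computation behind Theorem \ref{t:unit} follows the method that Frenkel and Teleman \cite{FT} used for vacuum and Verma modules. It rests on \cite{FGT}.

\subsection{Leitfaden}

In \S\ref{s:line} we set up Laurent expansions and state the results we import. In \S\ref{s:fusion} we construct the fusion of a bimodule with the vacuum. Theorem \ref{t:main} is proved in \S\ref{s:gauge}, and Theorem \ref{t:linkage} in \S\ref{s:central}. The proof of Theorem \ref{t:unit} in \S\ref{s:unit} is independent of the other sections.

\subsection{Conventions}

DG categories are cocomplete and functors are continuous. We write $\Hom$ for complexes of morphisms and $\TwoHom$ for categories of functors. Group actions are strong unless decorated by $w$. Loop groups act on Kac-Moody modules at the critical level, so their conjugation actions on categories of functors are untwisted. A continuous right adjoint of an equivariant functor is automatically equivariant; we use this without comment.

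\section{Categories over the line}\label{s:line}

\subsection{}

This section explains how to expand morphisms in Laurent series, and recalls the structures on Kac-Moody modules at two colliding points.

\subsection{Connections on morphisms}

Let $X=\on{Spec}k[z]$, and let $j:X^\circ\to X$ be the complement of $0$. Let $D(X)=\QCoh(X_{dR})$ be the symmetric monoidal category of left $D$-modules. By a category (or functor) \emph{over $X$}, we mean a $D(X)$-linear one.

For $\sD$ over $X$, put $\sD^{qc}=\sD\otimes_{D(X)}\QCoh(X)$. For $P,Q\in\sD$, put
\[
[P,Q]\coloneqq H^0\Hom_{\sD^{qc}}(P,Q)=H^0\Hom_{\sD}(D_X\otimes P,Q).
\]
This is $H^0$ of the inner Hom in $D(X)$, so it is a $k[z]$-module with a connection $\partial$. Composition satisfies the Leibniz rule, morphisms in $\sD$ give horizontal elements, and functors over $X$ respect these structures.

Recall that $P$ is \emph{ULA} if it is compact in $\sD^{qc}$.

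\subsection{Specialization}

Let $\sD_0$ be a DG category, regarded as a category over $X$ through the fiber functor $D(X)\to\Vect$ at $0$. Let $\rho:\sD\to\sD_0$ be a functor over $X$.

\begin{lem}\label{l:sp}
For ULA objects $P,Q\in\sD$ there are $k[z^{\pm1}]$-linear maps
\[
\spe:[j^*P,j^*Q]\to \big(H^0\Hom_{\sD_0}(\rho P,\rho Q)\big)((z)).
\]
They respect composition and carry $\partial$ to $\partial_z$. For a morphism $x:P\to Q$ in $\sD$, we have $\spe(j^*x)=\rho(x)$.
\end{lem}

\begin{proof}
The fiber of $X\to X_{dR}$ at $0$ is $\on{Spf}k[[z]]$. Therefore $[\rho P,\rho Q]=\big(H^0\Hom(\rho P,\rho Q)\big)[[z]]$, with connection $\partial_z$. The functor $\rho$ maps $[P,Q]$ to this module. Now invert $z$, and note that compactness of $P$ in $\sD^{qc}$ gives
\[
[j^*P,j^*Q]=H^0\Hom_{\sD^{qc}}(P,Q[z^{-1}])=[P,Q][z^{-1}].\qedhere
\]
\end{proof}

\subsection{Loop groups and averaging}

Let $B^+$ be the completion of $k[z,t]$ along $t(t-z)$. The rings
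\[
B^+\ \subset\ B^\flat=B^+[t^{-1}]\ \subset\ B=B^+[t^{-1},(t-z)^{-1}]
\]
define loop groups $\sG^+\subset\sG^\flat\subset\sG$ over $X_{dR}$. The quotient $\sG/\sG^+$ is a Beilinson-Drinfeld Grassmannian, so it is ind-proper over $X$. Expansion at $t=0$ maps $\sG^\flat$ to $G(K)$ and identifies $\sG^\flat/\sG^+$ with $\Gr_G\times X$.

Let $\sG^+_{mv}\subset\sG_{mv}$ be the arc and loop groups at the moving point $t=z$ alone. Over $X^\circ$ we have
\[
\sG^\flat=G(K)\times\sG^+_{mv},\qquad \sG=G(K)\times\sG_{mv}.
\]
At $z=0$, both $\sG^\flat$ and $\sG$ have fiber $G(K)$.

\begin{lem}\label{l:av}
Let $H\subset H'$ be two of the groups $\sG^+,\sG^\flat,\sG$, and let $H'$ act on a category $\sD$ over $X$. Then $\Oblv:\sD^{H'}\to\sD^H$ has a left adjoint $\Av_!^{H\to H'}$. It is a functor over $X$, it commutes with all $H'$-equivariant functors, and it preserves compact objects and ULA objects. The corresponding statements hold for $\sG_{mv}^+\subset\sG_{mv}$ and for $G(O)\subset G(K)$.
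\end{lem}

\begin{proof}
If $H$ is the arc group, then $H'/H$ is ind-proper. As is standard, the left adjoint is then convolution with $\omega_{H'/H}$, and convolution commutes with equivariant functors.

Now let $H=\sG^\flat$. The functor $\sD^{\sG^\flat}\to\sD^{\sG^+}$ is conservative, so the objects $\Av_!^{\sG^+\to\sG^\flat}(x)$ generate $\sD^{\sG^\flat}$ under colimits. On such an object, the desired left adjoint is defined and equals $\Av_!^{\sG^+\to\sG}(x)$. So it is defined everywhere. Its compatibility with equivariant functors, including tensoring by objects of $D(X)$, can be checked on these generators.

In each case the right adjoint $\Oblv$ is continuous and $D(X)$-linear. So $\Av_!$ preserves compactness, both before and after applying $(-)^{qc}$.
\end{proof}

\subsection{Kac-Moody modules at two points}\label{ss:imports}

For $n\geq1$, let $G_n=G(O/t^n)$. Inflation to $\fg[[t]]$ followed by induction is a $G(O)$-equivariant functor $L_n:\fg_n\mod\to\sC$. It sends $U(\fg_n)$ to $\bV_n$, and these objects compactly generate $\sC$. So $L_n$ has a continuous right adjoint $L_n^R$.

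In \cite[\S\S2, 4, 5 and the appendices]{GLC2}, $\sC$ is extended to a unital factorization category with commuting actions of the loop group and of sheaves on opers. We use the following parts of this structure.

\begin{enumerate}[(a)]
\item \emph{Factorization.} There are categories $\sC_X$ and $\sC_{mv}$ over $X$ of Kac-Moody modules at the points $\{0,z\}$ and $\{z\}$. They carry actions of $\sG$ and $\sG_{mv}$. Equivariantly, the fiber of $\sC_X$ at $0$ is $\sC$, and its restriction to $X^\circ$ is that of $\sC\otimes\sC_{mv}$.

\item \emph{Induced modules.} The vacuum $\bV\in\KL\coloneqq\sC_{mv}^{\sG^+_{mv}}$ is ULA as an object of $\sC_{mv}$. Let $G_n'$ be the smooth affine group scheme over $X$ of maps from the divisor $t^n(t-z)=0$ to $G$. It is a quotient of $\sG^+$ with prounipotent kernel, and it maps onto $G_n\times X$. Induction gives a $\sG^+$-equivariant functor $L_n':\fg_n'\mod\to\sC_X^{qc}$ preserving compact objects.

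\item \emph{Insertion of the vacuum.} Induction from $\fg\otimes B^\flat$ gives a $\sG^\flat$-equivariant functor $u:\sC\otimes D(X)\to\sC_X$. It is the identity at $0$, and it is $M\mapsto M\boxtimes\bV$ over $X^\circ$. The composite $uL_n$ is restriction along $\fg_n'\to\fg_n$ followed by $L_n'$.

\item \emph{The center.} The action of $\IndCoh^!(\Op)$ has versions for $\sC_X$ and $\sC_{mv}$, with $\Op$ replaced by the indschemes $\Op_X$ and $\Op_{mv}$ of opers on the corresponding punctured discs. These commute with the loop groups and are compatible with (a).
\end{enumerate}

Define $\sH_X$ and $\sH_{mv}$ as the categories of equivariant endofunctors over $X$ of $\sC_X$ and $\sC_{mv}$. Restriction to $z=0$ is a monoidal functor $\rho:\sH_X\to\sH$ over $X$. By (d), a function $b$ on $\Op_X$ defines elements $b^\ell,b^r\in[F,F]$ for each $F\in\sH_X$, and similarly for $\sH_{mv}$.

\subsection{The birth of opers}\label{ss:birth}

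The algebra $[\bV,\bV]$ consists of functions of a point $z$ and an oper on the unpunctured disc at $z$. Let $A\in\ld\fg\otimes[\bV,\bV]$ be the value at $z$ of the connection matrix.

For a finite dimensional representation $W$ of $\ld G$, let $S_W$ be the corresponding Satake sheaf, acting on $\KL$ by convolution. We normalize geometric Satake to match the Feigin-Frenkel isomorphism. The birth of opers (\cite[\S5.5]{BD}, \cite[Theorem 5.2.5]{GLC2}) identifies $S_W\star\bV$ with the twist of $\bV$ by the flat bundle attached to $W$ and the universal oper, compatibly with tensor products.

In the canonical form of opers, that bundle is trivial with connection $\partial+A$. So the theorem provides invertible elements $\beta_W\in[S_W\star\bV,W\otimes\bV]$, natural in $W$, such that
\begin{equation}\label{eq:beta}
\partial\beta_W=-A\beta_W,\qquad \beta_{k}=1,\qquad \beta_{W\otimes W'}=\beta_W\circ(S_W\star\beta_{W'}).
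\end{equation}
In the last formula, $\beta_W$ is extended by the identity of $W'$.

\section{Fusion of bimodules}\label{s:fusion}

\subsection{}

Here we find compact generators of $\sH$, and we show that fusing a compact object with the vacuum gives a ULA object.

\subsection{}

Both statements reduce to the following finite dimensional one. Let $S$ be $\on{Spec}k$ or $X$. Let $H\to Q$ be a homomorphism of smooth affine group schemes over $S$, and let $W$ be a representation of $H$ on a vector bundle.

\begin{lem}\label{l:fd}
In the category of $H$-equivariant $\QCoh(S)$-linear functors $\fq\mod\to\fh\mod$, we have
\[
\Hom(W\otimes-,\Phi)=\Hom_{\Rep(H)}\big(W,\Phi(U(\fq))\big).
\]
In particular, $W\otimes-$ is compact.
\end{lem}

\begin{proof}
Evaluation on $U(\fq)$ identifies such functors with modules for the Harish-Chandra pair $(\fh\times\fq,H)$. The module $W\otimes U(\fq)$ is induced from the $H$-representation $W$, which gives the formula. The right hand side commutes with colimits in $\Phi$, because cohomology on $\mathbb{B}H$ does \cite[Theorem 1.4.2]{DG}.
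\end{proof}

\subsection{Compact generators}

For $n\geq1$ and a finite dimensional representation $W$ of $G_n$, put
\[
\Phi_{n,W}=L_n\circ(W\otimes-)\circ L_n^R\in\TwoEnd_{G(O)}(\sC),\qquad
F_{n,W}=\Av_!^{G(O)\to G(K)}(\Phi_{n,W})\in\sH.
\]

\begin{prop}\label{p:gens}
The objects $F_{n,W}$ compactly generate $\sH$.
\end{prop}

\begin{proof}
By adjunction, maps $F_{n,W}\to F$ are $G(O)$-equivariant maps from $W\otimes-$ to $L_n^RFL_n$. The kernel of $G(O)\to G_n$ is prounipotent, so these are the same as $G_n$-equivariant maps. Lemma \ref{l:fd} then gives
\[
\Hom_\sH(F_{n,W},F)=\Hom_{\Rep(G_n)}\big(W,\Hom_\sC(\bV_n,F(\bV_n))\big).
\]
Hence $F_{n,W}$ is compact.

Suppose these complexes vanish for all $n$ and $W$. Then $\Hom(\bV_n,F(\bV_n))=0$ for all $n$. For $m\leq n$, the object $\bV_m$ is $L_n$ of a perfect complex, so it lies in the thick subcategory generated by $\bV_n$. Therefore $\Hom(\bV_m,F(\bV_{m'}))=0$ for all $m,m'$, and $F=0$.
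\end{proof}

\subsection{The vacuum bimodule}

Regard $\bV$ as a $\sG_{mv}^+$-equivariant functor $v:D(X)\to\sC_{mv}$. Since $\bV$ is ULA, $v$ has a right adjoint $v^R$ over $X$. Define
\[
\sP\coloneqq\Av_!^{\sG^+_{mv}\to\sG_{mv}}(vv^R)\in\sH_{mv}.
\]
By adjunction, there is a morphism $\eta:\bV\to\sP(\bV)$ in $\KL$ such that, for every $F\in\sH_{mv}$, the map
\begin{equation}\label{eq:corep}
[\sP,F]\to[\bV,F(\bV)],\qquad e\mapsto e\cdot\eta\coloneqq e_{\bV}\circ\eta
\end{equation}
is an isomorphism of $D$-modules. The right hand side is computed in $\KL$.

\subsection{Fusion with the vacuum}

\begin{prop}\label{p:ins}
There is a DG functor $\ins:\sH\to\sH_X$ with natural isomorphisms
\[
\rho(\ins F)\simeq F,\qquad j^*\ins F\simeq F\boxtimes j^*\sP.
\]
It sends compact objects to ULA objects.
\end{prop}

\begin{proof}
\step1 By \S\ref{ss:imports} (b) and (c), the objects $u(\bV_n)$ are ULA. So $u$ has a right adjoint $u^R$ over $X$. For $F\in\sH$, the functor $uFu^R$ is $\sG^\flat$-equivariant, and we define
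\[
\ins F\coloneqq\Av_!^{\sG^\flat\to\sG}(uFu^R).
\]

\step2 By Lemma \ref{l:av}, averaging commutes with restriction to $0$ and to $X^\circ$. At $0$, the functor $u$ is the identity and $\sG^\flat=\sG$. This gives the first isomorphism.

Over $X^\circ$, we have $uFu^R=F\boxtimes vv^R$, and we are averaging from $G(K)\times\sG^+_{mv}$ to $G(K)\times\sG_{mv}$. This averaging commutes with the $\sG_{mv}$-equivariant functor $F\boxtimes-$, which gives the second isomorphism.

\step3 ULA objects form a thick subcategory. So by Proposition \ref{p:gens}, it remains to treat $F=F_{n,W}$. The assignment $\Phi\mapsto u\Phi u^R$ is $\sG^\flat$-equivariant, and $\sG^\flat/\sG^+=\Gr_G\times X$. Therefore
\[
uF_{n,W}u^R=\Av_!^{\sG^+\to\sG^\flat}(u\Phi_{n,W}u^R),\qquad
\ins F_{n,W}=\Av_!^{\sG^+\to\sG}(u\Phi_{n,W}u^R).
\]
By Lemma \ref{l:av}, it suffices to show that $u\Phi_{n,W}u^R$ is compact among $\sG^+$-equivariant $\QCoh(X)$-linear endofunctors $\Phi$ of $\sC_X^{qc}$.

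By \S\ref{ss:imports} (c) and adjunction,
\[
\Hom(u\Phi_{n,W}u^R,\Phi)=\Hom\big(W\otimes-,\ (L_n')^R\,\Phi\,uL_n\big).
\]
The right hand side is computed among $\sG^+$-equivariant functors $\fg_n\mod\otimes\QCoh(X)\to\fg_n'\mod$. As the kernel of $\sG^+\to G_n'$ is prounipotent, these are the same as $G_n'$-equivariant functors. Now $(L_n')^R$ is continuous by \S\ref{ss:imports} (b). So Lemma \ref{l:fd}, applied to $G_n'\to G_n\times X$, shows that this complex commutes with colimits in $\Phi$.
\end{proof}

\subsection{}\label{ss:spF}

Let $E=[\sP,\sP]$, a $k[z]$-algebra with derivation $\partial$. Let $F\in\sH$ be compact. For $e\in E$, we regard $1\boxtimes e$ as an element of $[j^*\ins F,j^*\ins F]$ and apply Lemma \ref{l:sp}. This gives a homomorphism of differential algebras
\[
\spe_F:E\to\big(H^0\End(F)\big)((z)).
\]

Let $x:F\to F'[i]$ be a morphism of compact objects. Then $x\boxtimes1=j^*\ins(x)$ commutes with $1\boxtimes e$, and it specializes to $x$. Hence $x$ intertwines each Laurent coefficient of $\spe_F(e)$ with the same coefficient of $\spe_{F'}(e)$. In particular, $\spe_F$ takes values in the commutative ring $Z_F((z))$.

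\section{The gauge transformation}\label{s:gauge}

\subsection{}

We now construct the gauge transformation for $\sP$, transport it by $\spe_F$, and prove Theorem \ref{t:main}.

\subsection{The two opers of the vacuum bimodule}

For a function $b$ on $\Op_{mv}$, naturality gives
\begin{equation}\label{eq:lr}
b^\ell\cdot\eta=\eta\circ b_{\bV},\qquad b^r\cdot\eta=\sP(b_{\bV})\circ\eta.
\end{equation}
By \eqref{eq:corep}, the elements $b^\ell,b^r\in E$ therefore depend only on $b_{\bV}$, that is, on the restriction of $b$ to opers regular at $z$.

Let $a$ be a linear coordinate on $\ld\fg^{p_1}$, and write $a(t)$ for the corresponding component of an oper. The function
\[
\widetilde a=\Res_{t=z}\frac{a(t)\,dt}{t-z}
\]
on $\Op_{mv}$ restricts to $a(z)$ on regular opers. Let $A^\ell,A^r\in p_{-1}+\ld\fg^{p_1}\otimes E$ be the elements with coordinates $\widetilde a^\ell$ and $\widetilde a^r$.

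\begin{prop}\label{p:gamma}
There are elements $\gamma_W\in\End(W)\otimes E$, natural in the finite dimensional representation $W$ of $\ld G$, such that
\[
\gamma_k=1,\qquad \gamma_{W\otimes W'}=\gamma_{W'}\gamma_W,\qquad \partial\gamma_W=\gamma_WA^\ell-A^r\gamma_W.
\]
The middle equation holds in $\End(W)\otimes\End(W')\otimes E$.
\end{prop}

\begin{proof}
Being equivariant, $\sP$ induces an endofunctor of $\KL$ commuting with convolution. For $x\in[\bV,\sP(\bV)]$, let $T_W(x)\in\End(W)\otimes[\bV,\sP(\bV)]$ be the composite
\[
W\otimes\bV\xrightarrow{\beta_W^{-1}}S_W\star\bV\xrightarrow{S_W\star x}S_W\star\sP(\bV)\simeq\sP(S_W\star\bV)\xrightarrow{\sP(\beta_W)}W\otimes\sP(\bV).
\]
Using \eqref{eq:corep}, define $\gamma_W$ by $T_W(\eta)=\gamma_W\cdot\eta$. It is natural in $W$, and $\gamma_k=1$.

The last formula of \eqref{eq:beta} gives $T_{W\otimes W'}(x)=T_W(T_{W'}(x))$, where $T_W$ is applied to each matrix entry. Elements $e\in E$ are equivariant natural transformations, so $T_W(e\cdot x)=e\cdot T_W(x)$. Hence
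\[
T_{W\otimes W'}(\eta)=T_W(\gamma_{W'}\cdot\eta)=\gamma_{W'}\gamma_W\cdot\eta .
\]

Finally, $\eta$ and the isomorphism $S_W\star\sP(\bV)\simeq\sP(S_W\star\bV)$ are horizontal. The Leibniz rule and \eqref{eq:beta} give
\[
\partial T_W(\eta)=T_W(\eta)\circ A-\sP(A)\circ T_W(\eta).
\]
By \eqref{eq:lr} and the definition of $A^r$, the right hand side is $(\gamma_WA^\ell-A^r\gamma_W)\cdot\eta$.
\end{proof}

\subsection{Specialization of the center}

Keep $a$ as above. On $\Op$, write $a(t)=\sum_m a_mt^{-m-1}$ with $a_m\in\fZ$.

\begin{lem}\label{l:center}
Let $F\in\sH$ be compact and let $\epsilon\in\{\ell,r\}$. Then the action $b\mapsto b^\epsilon$ of $\fZ$ on $F$ factors through some $\Fun(\Op_n)$, and
\[
\spe_F(\widetilde a^\epsilon)=\sum_m a_m^\epsilon z^{-m-1}.
\]
\end{lem}

\begin{proof}
We take $\epsilon=\ell$. For $\epsilon=r$, one composes on the other side throughout.

The unit of $\IndCoh^!(\Op)$ is $\colim_n\omega_n$, where $\omega_n$ is the pushforward of the unit from $\Op_n$. By compactness, $F$ is a retract of $\iota(\omega_n)\circ F$ for some $n$. This proves the first claim. It also shows that a function on $\Op\times X^\circ$ vanishing on $\Op_n\times X^\circ$ acts by zero on $F\otimes\sO_{X^\circ}$.

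Choose $N\geq 0$ such that $t^Na(t)$ has no pole on $\Op_n$. Consider the following function on $\Op_X$, which is regular across $z=0$:
\[
c=(\Res_{t=0}+\Res_{t=z})\ \frac{t^Na(t)\,dt}{t-z}.
\]
We compute the specialization of $c^\ell\in[\ins F,\ins F]$ in two ways.

Over $X^\circ$, we have $\Op_X=\Op\times\Op_{mv}$, and the two residues act on the two factors of $F\boxtimes\sP$. The first residue vanishes on $\Op_n\times X^\circ$, so it acts by zero. The second agrees with $z^N\widetilde a$ on opers regular at $z$, so it acts on $\sP$ by $z^N\widetilde a^\ell$. Therefore
\[
\spe(j^*c^\ell)=z^N\spe_F(\widetilde a^\ell).
\]

On the other hand, $\spe(j^*c^\ell)$ is the restriction of $c^\ell$ to the formal neighborhood of $z=0$. There the connection identifies the fibers of $\Op_X$ with $\Op$ through the expansion $(t-z)^{-1}=\sum_{i\geq0}z^it^{-i-1}$. So $c$ restricts to $\sum_{i\geq0}z^ia_{N-i-1}$.

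Comparing the two answers gives $\spe_F(\widetilde a^\ell)=\sum_{m<N}a_m^\ell z^{-m-1}$. Since $a_m^\ell=0$ for $m\geq N$, this is the claim.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{t:main}]
Compact generation is Proposition \ref{p:gens}. For compact $F$, put
\[
g_{F,W}=\spe_F(\gamma_W)\in\End(W)\otimes Z_F((z)).
\]
The ring $Z_F((z))$ is commutative. By Proposition \ref{p:gamma}, these matrices form a tensor endomorphism of the fiber functor of $\Rep(\ld G)$ over that ring. By Tannakian duality, they come from a unique $g_F\in\ld G(Z_F((z)))$.

Apply $\spe_F$ to the differential equation of Proposition \ref{p:gamma}. By Lemma \ref{l:center}, we obtain
\[
\partial_zg_F=g_FA_F^\ell(z)-A_F^r(z)g_F.
\]
Renaming $z$ as $t$, this says that $(A_F^\ell,A_F^r,g_F)\in\Isom(Z_F)$. Let $\zeta_F$ be the corresponding continuous homomorphism. It has property (2) by construction.

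The algebra $\Fun(\Isom)$ is topologically generated by the Laurent coefficients of the entries of $A_1$, $A_2$ and $g$. Their images under $\zeta_F$ are coefficients of series $\spe_F(e)$, with $e\in E$ independent of $F$. So (1) follows from \S\ref{ss:spF}.
\end{proof}

\section{Application to central characters}\label{s:central}

\subsection{}

This section proves Theorem \ref{t:linkage}. Throughout, $\chi,\chi'\in\Op(k)$ have non-isomorphic local systems, and $\sA=\IndCoh^!(\Op)$.

\subsection{}

First, the two opers remain inequivalent over any ring.

\begin{lem}\label{l:empty}
If a commutative $k$-algebra $R$ admits a point $(\chi',\chi,g)\in\Isom(R)$, then $R=0$.
\end{lem}

\begin{proof}
Embed $\ld G$ in some $SL(W)$, so that it is closed in $\End(W)$. The solutions in $\End(W)((t))$ of the linear equation in \eqref{eq:isom} form a finite dimensional $k$-vector space. Choose a basis $s_1,\dots,s_d$. Choose finite linear combinations $c_1,\dots,c_d$ of Laurent coefficients of matrix entries such that $c_i(s_{i'})=\delta_{ii'}$.

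Every linear functional $R\to k$ sends $g$ to a solution, so it kills $g-\sum c_i(g)s_i$. Hence $g=\sum r_is_i$ with $r_i=c_i(g)\in R$. The condition $g\in\ld G(R((t)))$ is a system of polynomial equations over $k$ in $r_1,\dots,r_d$. If $R\neq0$, this system has a solution in $k$ by the Nullstellensatz. That solution is an isomorphism of the two local systems, a contradiction.
\end{proof}

\subsection{}

Enumerate the coordinates $a_m-a_m(\chi)$ on $\Op$ as $b_1,b_2,\dots$, where $a$ runs over a basis of linear coordinates and $m\in\mathbb{Z}$. Form the Koszul objects
\[
\kappa_{\chi,N}=\bigotimes_{i\leq N}\on{Cone}(b_i:1_\sA\to1_\sA),\qquad \kappa_\chi=\colim_N\kappa_{\chi,N}\in\sA.
\]
Define $b_i'$ and $\kappa_{\chi'}$ similarly. We omit $\iota$ from the notation.

\begin{prop}\label{p:koszul}
For every $F\in\sH$, we have $\kappa_{\chi'}\circ F\circ\kappa_\chi=0$.
\end{prop}

\begin{proof}
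We may assume $F$ is compact. Let $R$ be the quotient of $Z_F$ by all the elements $(b_i')^\ell$ and $b_i^r$. By Theorem \ref{t:main}, there is a point $(\chi',\chi,g_F)\in\Isom(R)$, so $R=0$. Hence, for all large $N$, those elements with $i\leq N$ generate the unit ideal of $Z_F$.

Put $Q=\kappa_{\chi',N}\circ F\circ\kappa_{\chi,N}$. Each of those elements acts on $Q$ with square zero. By naturality, it acts with square zero on the $Z_F$-module $\Ext^\bullet(F,Q)$. So this module vanishes. But $Q$ is built from $F$ by finitely many cones, so $Q=0$.
\end{proof}

\subsection{}

\begin{proof}[Proof of Theorem \ref{t:linkage}]
\step1 Let $p_\chi:\sC\to\sC_\chi$ be the projection. It is equivariant and $\sA$-linear, and its image generates $\sC_\chi$. The fiber of $\kappa_\chi$ at $\chi$ is an exterior algebra with zero differential. Therefore $p_\chi$ is a direct summand of $p_\chi\circ\kappa_\chi$. The same holds for $\chi'$.

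\step2 We claim that the functors $p_{\chi'}\circ F$, for $F\in\sH$, generate $\TwoHom_{G(K)}(\sC,\sC_{\chi'})$ under colimits.

As $\sC$ is dualizable, the image of $\TwoHom(\sC,\sC)$ generates $\TwoHom(\sC,\sC_{\chi'})$. For any $G(K)$-category $\sD$, the image of
\[
\sD\xrightarrow{\Av_*}\sD^{G(O)}\xrightarrow{\Av_!}\sD^{G(K)}
\]
generates the target. Indeed, the first functor identifies $G(O)$-coinvariants with invariants \cite{Be}, and the second has a conservative right adjoint. Both commute with equivariant functors, so the claim follows.

\step3 For $F\in\sH$, the functor $p_{\chi'}F\kappa_\chi$ is a summand of $p_{\chi'}\kappa_{\chi'}F\kappa_\chi$, which vanishes by Proposition \ref{p:koszul}. By Step 2, precomposition with $\kappa_\chi$ kills all of $\TwoHom_{G(K)}(\sC,\sC_{\chi'})$.

Now let $\Phi:\sC_\chi\to\sC_{\chi'}$ be equivariant. Then $\Phi p_\chi$ is a summand of $\Phi p_\chi\kappa_\chi=0$. As the image of $p_\chi$ generates, $\Phi=0$. This proves (1).

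\step4 For (2), write $F$ as a filtered colimit of compact objects $F_\alpha$. By Theorem \ref{t:main},
\[
N\coloneqq H^iF(M)=\colim_\alpha H^iF_\alpha(M)
\]
is a discrete $\Fun(\Isom)$-module. The first copy of $\fZ$ acts as the center of the enveloping algebra, and the second acts by $\chi$.

Suppose $N$ has a nonzero submodule or quotient with central character $\chi'$. Then its $\chi'$-eigenspace, or its space of $\chi'$-coinvariants, is nonzero. This is a discrete $\Fun(\Isom)$-module on which the two copies of $\fZ$ act by $\chi'$ and $\chi$. The quotient of $\Fun(\Isom)$ by the annihilator of a nonzero vector then contradicts Lemma \ref{l:empty}.

\step5 Finally, by \cite[Theorem 11.19.1]{Ra}, the Whittaker coinvariants of $\sC_\chi$ are $\IndCoh^*(\Op)\otimes_\sA\Vect$. The $\sA$-module $\IndCoh^*(\Op)$ is free of rank one \cite[\S3]{GLC2}, so this category is $\Vect$. Hence $\sC_\chi\neq0$.
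\end{proof}

\section{Self-extensions of the unit}\label{s:unit}

\subsection{}

We turn to Theorem \ref{t:unit}, so $G$ is now semisimple and simply connected. We use the genuine weak actions of \cite{Ra}. Let $U$ be the completed enveloping algebra at the critical level. In this section, $G(O)$ acts on $\bV_n=U/U\cdot t^n\fg[[t]]$ by \emph{conjugation}.

\subsection{}

\begin{lem}\label{l:end}
There is a natural isomorphism $\End_\sH(\id_\sC)\simeq\lim_nC^\bullet(\fg[[t]],\fg;\bV_n)$, where $C^\bullet$ denotes continuous relative cochains.
\end{lem}

\begin{proof}
\step1 Let $\sE$ be the inner Hom from $\sC$ to $\Vect$ in $G(K)\mod_{weak}$. The universal property of $\sC$ \cite[\S\S11.8--11.9]{Ra} identifies $\sH$ with $\sE^{G(K),w}$, sending $\id_\sC$ to $\Oblv$.

We claim that $\sE^{G(K),w}\to\sE^{G(O),w}$ is fully faithful. It has a left adjoint $\Av_!^w$, and we must show that the counit $\Av_!^w(x)\to x$ is an isomorphism. An object $x$ is an equivariant functor $\Vect\to\sE$, and such functors commute with $\Av_!^w$. So it suffices to treat the trivial representation $k$ of $G(K)$.

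Under our hypothesis on $G$, the indscheme $\Gr_G$ is reduced and is an increasing union of $G(O)$-stable Schubert varieties $Y_i$ \cite[\S4.5]{BD}. As in the proof of \cite[Proposition 9.11.1]{Ra}, the $G(O)$-representation underlying $\Av_!^w(k)$ is $\colim_i R\Gamma(Y_i,\sO)^\vee$. Since $R\Gamma(Y_i,\sO)=k$ \cite[Theorem 8.2.2]{Ku}, the claim follows.

\step2 The category $\sE^{G(O),w}$ consists of $\Rep(G(O))$-linear functors $\sC^{G(O),w}\to\Rep(G(O))$. By \cite[Theorem 10.8.1]{Ra}, $\sC^{G(O),w}$ is generated by compact objects that are bounded below, and $\bV_n$ is one of them. Let $h_n$ be the inner Hom out of $\bV_n$. It is continuous, $\Rep(G(O))$-linear and left $t$-exact.

The invariant vectors $1\in\bV_n$ define a map $\colim_nh_n\to\Oblv$. We check that it is an isomorphism on a compact object $M$. Both sides are then bounded below, so we may forget the $G(O)$-action. The map becomes the isomorphism $\colim_nC^\bullet(t^n\fg[[t]];M)\to M$.

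By Yoneda, $\End(\Oblv)=\lim_n\Hom_{\Rep(G(O))}(k,\bV_n)$. Relative cochains compute these terms.
\end{proof}

\subsection{}\label{ss:fgt}

Identify $\fg$ with its dual by a nondegenerate invariant form $(\,,)$. Let $P_i$ be homogeneous generators of the invariant polynomials, of degrees $d_i\geq2$. We use the following theorem from \cite{FGT}; see also \cite[Theorem 2.5]{Sl}.

\emph{The algebra $H^\bullet(\fg[[t]],\fg;\Fun(\fg[[t]]))$ is free graded commutative. Its generators in degree $0$ are the Taylor coefficients of $P_i(\xi)$, for $\xi\in\fg[[t]]$. Its generators in degree $1$ are the Taylor coefficients of the cocycles $x\mapsto dP_i(\xi)(\partial_tx)$.}

For the PBW filtration, $\on{gr}\bV_n=\Fun(t^{-n}\fg[[t]])$. Multiplication by $t^n$ identifies this $G(O)$-module with $\Fun(\fg[[t]])$. So its cohomology is freely generated by the coefficients of $t^{-m-1}$ in $P_i(\xi)$ for $m<nd_i$, and in $dP_i(\xi)(\partial_tx)$ for $m<n(d_i-1)$.

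\subsection{}

As in \cite{FT}, we lift these generators by varying the level. By \cite{FF}, the vacuum vertex algebra has central vectors $\Sigma_i$ of conformal weight $d_i$ and symbol $P_i$. Let $\Sigma_{i,m}\in\fZ$ be the coefficient of $t^{-m-1}$ in the corresponding field.

Regard $\Sigma_i\in U(t^{-1}\fg[t^{-1}])$ as a vector at level $crit+\hbar(\,,)$, with $\hbar^2=0$. For $x\in\fg$ and $s\geq0$, write $xt^s\cdot\Sigma_i=\hbar\,\phi_{i,s}(x)$. Then $\phi_{i,0}=0$, and $\phi_{i,s}(x)$ has weight $d_i-s$. The symbol of $\phi_{i,1}(x)$ is the derivative of $P_i$ in the direction $x$.

Define $\delta_{i,m}:\fg[[t]]\to U$ by $[y,\Sigma_{i,m}]=\hbar\,\delta_{i,m}(y)$, computed at the deformed level. This is a relative $1$-cocycle, and the commutator formula gives
\begin{equation}\label{eq:delta}
\delta_{i,m}(xt^r)=\sum_{s=1}^{r}\binom{r}{s}\phi_{i,s}(x)_{(m+r-s)}.
\end{equation}
So $\delta_{i,m}(y)$ has PBW degree at most $d_i-1$. Its symbol in that degree is the coefficient of $t^{-m-1}$ in $dP_i(\xi)(\partial_ty)$.

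For a vector $v$ of weight $w$, the mode $v_{(m)}$ is a sum of ordered monomials of length at most $w$ and total $t$-degree $m+1-w$. If $n\geq1$ and $m\geq nw$, the last factor of each monomial lies in $t^n\fg[[t]]$. Hence $\Sigma_{i,m}$ maps to zero in $\bV_n$ for $m\geq nd_i$. By \eqref{eq:delta}, $\delta_{i,m}$ maps to zero for $m\geq n(d_i-1)$.

\subsection{}

\begin{proof}[Proof of Theorem \ref{t:unit}]
Totally order the pairs $\alpha=(i,m)$ so that $m/(d_i-1)$ is nondecreasing. Consider the $U$-valued cocycles
\begin{equation}\label{eq:basis}
(\text{monomial in the }\Sigma_{i,m})\cdot\delta_{\alpha_1}\cup\dots\cup\delta_{\alpha_p},\qquad\alpha_1<\dots<\alpha_p.
\end{equation}
Their projections to $\bV_n$ are continuous, by the degree count above.

Call such a cocycle \emph{$n$-admissible} if $m<nd_i$ for each factor $\Sigma_{i,m}$, and $m<n(d_i-1)$ for each factor $\delta_{i,m}$. If it is not $n$-admissible, then either a central factor or the last factor $\delta_{\alpha_p}$ maps to zero in $\bV_n$. So the whole cocycle does.

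By \S\ref{ss:fgt}, the symbols of the $n$-admissible cocycles form a basis for the cohomology of $\on{gr}\bV_n$. The PBW filtration on cochains is exhaustive and bounded below. Hence the $n$-admissible cocycles form a basis of $H^\bullet(\fg[[t]],\fg;\bV_n)$.

In particular, the transition maps on cohomology are surjective. Lemma \ref{l:end} gives
\[
\Ext^p_\sH(\id_\sC,\id_\sC)=\lim_nH^p(\fg[[t]],\fg;\bV_n),
\]
with $\fZ$ acting through the modules $\bV_n$.

Recall that $\Fun(\Op_n)$ is the polynomial algebra on the $\Sigma_{i,m}$ with $m<nd_i$ \cite[\S3.7]{BD}. Replace $\delta_{i,m}$ by $d\Sigma_{i,m}$ in \eqref{eq:basis}. This identifies the $n$th term of the limit with the quotient of $\Omega^p(\Op_n)$ by the forms divisible by some $d\Sigma_{i,m}$ with $m\geq n(d_i-1)$. Since $2n(d_i-1)\geq nd_i$, the restriction $\Omega^p(\Op_{2n})\to\Omega^p(\Op_n)$ factors through the $2n$th term. So the two inverse systems have the same limit, namely $\Omega^p(\Op)$.
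\end{proof}

\end{document}
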